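\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\co}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\sZ}{\mathscr Z}
\newcommand{\sK}{\mathscr K}
\newcommand{\sM}{\mathscr M}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gb}{\mathfrak b}
\newcommand{\gd}{\mathfrak d}
\newcommand{\gf}{\mathfrak f}
\newcommand{\gS}{\mathfrak S}
\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathrm N}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
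\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}

\title[Cubic and quartic points of the plane]
{Distribution of cubic and quartic points of the projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d$ be $3$ or $4$. We count the closed points of $\PP^2_\Q$ of degree $d$
and height at most $B$ which lie on no line and have Galois group $\gS_d$.
Their number is asymptotic to $c_dB^3\log B$, with an explicit Euler product
$c_d$. This proves Manin's conjecture, with Peyre's constant, for the Hilbert
schemes of three and of four points of the plane. We also count these points
under finitely many local conditions and find the distribution of their
discriminants.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $d$ be $3$ or $4$, and let $\cH_d$ be the Hilbert scheme of $d$ points of
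$\PP^2$ over $\Q$. A closed point $Z$ of $\PP^2$ of degree $d$ is a rational
point of $\cH_d$. Let $K$ be its residue field and $x=(x_0,x_1,x_2)\in K^3$ a
system of homogeneous coordinates. We write $\Delta_Z=\Delta_K$ for the
absolute value of the discriminant of $K$, and define the height of $Z$ by
\[
H(Z)=\N(x_0\co_K+x_1\co_K+x_2\co_K)^{-1}
\prod_{\sigma\colon K\to\C}\max_k|\sigma x_k|.
\]
We put
\[
\sZ_d=\left\{Z\ \left|\
\begin{array}{l}
\text{$Z$ is a closed point of degree $d$ lying on no line, and}\\
\text{the normal closure of $K$ has Galois group $\gS_d$}
\end{array}\right.\right\}
\]
and $\sZ_d(B)=\{Z\in\sZ_d\mid H(Z)\le B\}$. Our main result is as follows.

\begin{thm}\label{thm:main}
For $d=3,4$ we have $\#\sZ_d(B)\sim c_dB^3\log B$ as $B\to\infty$, where
\begin{align*}
c_3&=(96+24\pi^2)\prod_p(1-p^{-1})^2f_3(p^{-1}),\\
c_4&=(432+216\pi^2+9\pi^4)\prod_p(1-p^{-1})^2f_4(p^{-1}),\\
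f_3(t)&=1+2t+5t^2+6t^3+5t^4+2t^5+t^6,\\
f_4(t)&=1+2t+6t^2+10t^3+13t^4+10t^5+6t^6+2t^7+t^8.
\end{align*}
\end{thm}

This is the conjecture of Manin and Peyre \cite{FMT,Pey} for $\cH_d$, in the
form which allows a thin exceptional set. Let us explain why. Let
$U\subset\cH_d$ be the open set of reduced subschemes with no three geometric
points collinear. A rational point outside $\sZ_d$ either lies outside $U$ or
lifts to $(\PP^2)^d/G$ for a proper subgroup $G\subset\gS_d$. Hence
$\cH_d(\Q)\setminus\sZ_d$ is thin. The geometric Picard group of $\cH_d$ has
the rational basis $D$, $E/2$, where $D$ is the divisor of subschemes meeting
a given line and $E$ is the divisor of non-reduced subschemes. The
anticanonical class is $3D$, and $H^3$ is an anticanonical height. For
$d=3,4$ the effective cone is spanned by $E$ and $(d-1)D-E$; see \cite{ABCH}
and \cite[Sections 2, 3]{Man}. Peyre's invariants are therefore
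$\alpha(\cH_d)=(d-1)/18$ and $\beta(\cH_d)=1$, and the predicted constant is
\begin{equation}\label{eq:peyre}
c_d=\frac{d-1}{6}\,\tau(\cH_d),
\end{equation}
where $\tau(\cH_d)$ is the total mass of the Tamagawa measure $\tau$. We check
in Proposition \ref{prop:mass} that this agrees with the values above.

We prove a finer statement. Let $T$ be a finite set of primes. By a
{\em local condition} we mean a product $\Omega=\prod_v\Omega_v$ in which
$\Omega_\infty\subset U(\R)$ is semialgebraic, $\Omega_p\subset U(\Q_p)$ is
compact and open for $p\in T$, and $\Omega_p=U(\Q_p)$ for $p\notin T$. Let
$\sZ_d(\Omega,B)$ be the set of elements of $\sZ_d(B)$ which lie in $\Omega$.

\begin{thm}\label{thm:refined}
Let $d=3$ or $4$.
\begin{enumerate}[{\rm (1)}]
\item For any local condition $\Omega$ and any $0<\nu\le d-1$,
\[
\#\{Z\in\sZ_d(\Omega,B)\mid\Delta_Z\le B^\nu\}
=\left(\frac\nu6\,\tau(\Omega)+o(1)\right)B^3\log B\qquad(B\to\infty).
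\]
\item The number of $Z\in\sZ_d(B)$ with $\Delta_Z>B^{d-1}$ is $O(B^3)$.
\end{enumerate}
\end{thm}

Thus $\sZ_d$ is equidistributed with respect to $\tau$, and
$\log\Delta_Z/\log B$ becomes uniformly distributed in $[0,d-1]$. The adelic
closure of a thin set has measure zero (see \cite{BL}), so removing a further
thin set does not change Theorem \ref{thm:main}.

Points of bounded height over a fixed number field were counted by Schanuel
\cite{Scha}. For points of fixed degree, Schmidt \cite{Sch95} settled the
quadratic case, and Masser and Vaaler \cite{MV} the case of the line. Gao
\cite{Gao}, Widmer \cite{Wid} and Guignard \cite{Gui} treated projective
spaces whose dimension is large compared with the degree. In the plane, a
single rational line carries about $B^{d+1}$ points of degree $d$, so for
$d\ge3$ the main term of the total count does not see $\sZ_d$. Le Rudulier
\cite{LR} related this problem to Manin's conjecture and deduced the
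conjecture for $\cH_2$ from Schmidt's theorem. M\^anz\u a\c teanu \cite{Man}
treated $\cH_2$ over function fields, and obtained results for larger $d$ by
assuming the conjecture. Kass and Thorne \cite{KT} studied other heights on
$\cH_2$. Balestrieri, Destagnol, Lyczak, Park and Rome \cite{BDLPR} proved the
conjecture for the Hilbert schemes of two points of a family of quadric
surfaces. As far as we know, no case of $\cH_d$ with $d\ge3$ is in the
literature. We do not treat $d\ge5$ or other ground fields, and we do not make
the error term explicit.

We use two methods. When $\Delta_Z\le B^{2-\eps}$ we follow Schmidt and count
field by field. This is enough for $d=3$. For $d=4$, however, a third of the
points have $\Delta_Z>B^2$. The lattices in Schanuel's argument then have
large covolume, and we have no asymptotic formula for a single field. In this
range we count the pencil of conics through $Z$ instead. This pencil typically
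has a fixed line modulo an integer $m$ of size $B^3/\Delta_Z$, and we are able
to count such pencils for $m\le B^{1-\eps}$. The two ranges thus meet at
$\Delta_Z=B^2$.

The paper is arranged as follows. In Section \ref{sec:notation} we fix the
notation and compute the Tamagawa measures. In Section \ref{sec:pencil} we
attach a pencil and an ideal to a quartic point, and compare them. In Section
\ref{sec:mean} we derive two mean value results from the known counts of cubic
and quartic fields with splitting conditions. In Section \ref{sec:field} we
prove a form of Schanuel's theorem which is uniform in the field.

Sections \ref{sec:upper} and \ref{sec:count} concern $d=4$. In Section
\ref{sec:upper} we use the ideal to bound all the exceptional contributions.
In Section \ref{sec:count} we count pencils with a fixed line modulo $m$. We
finish the proofs in Section \ref{sec:density}.

\section{Notation and Tamagawa measures}\label{sec:notation}

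For a number field $K$, let $\gd$ be the different, $\kappa_K$ the residue of
$\zeta_K(s)$ at $s=1$, and $K_v=K\otimes\Q_v$. For an \'etale algebra $A$ over
$\Q_v$, let $\theta_A$ be the number of its automorphisms. If $v=p$, we write
$\co_A$ for the maximal order, $\Delta_A$ for the discriminant as a power of
$p$, and $\zeta_A(s)=\prod_{\mathfrak p}(1-\N\mathfrak p^{-s})^{-1}$, the
product being over the maximal ideals of $\co_A$. We give $\co_A$ the volume
$\Delta_A^{-1/2}$. On $\R$ we use the Lebesgue measure, and on $\C$ twice the
Lebesgue measure. On $K_\infty$ this is the measure of the Euclidean norm
$(\sum_\sigma|\sigma z|^2)^{1/2}$. The maximum norm of a vector is written
$\|\cdot\|$, and a Euclidean norm $|\cdot|$. Implied constants may depend on
an arbitrarily small $\eps>0$.

For a lattice $\Gamma$ of rank $n$, let $\det\Gamma$ be its covolume and
$\lambda_1(\Gamma)\le\dots\le\lambda_n(\Gamma)$ its successive minima. We use
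the following classical facts.

\begin{lem}\label{lem:lattice}
\begin{enumerate}[{\rm (1)}]
\item We have $\prod_k\lambda_k\asymp\det\Gamma$, and the ball of radius
$\rho$ about $0$ contains $O(\prod_k\max(1,\rho/\lambda_k))$ points of
$\Gamma$. A symmetric convex body $\mathcal R$ which contains $n$ independent
points of $\Gamma$ contains $O(\vol\mathcal R/\det\Gamma)$ points of $\Gamma$.
\item The dual lattice has a non-zero vector of length $O(1/\lambda_n)$.
\item Let $\mathcal R$ be a semialgebraic set of bounded complexity contained
in a ball of radius $\rho\gg\lambda_n$. Then any translate of $\Gamma$ has
$(\vol\mathcal R+O(\lambda_n\rho^{n-1}))/\det\Gamma$ points in $\mathcal R$.
\end{enumerate}
\end{lem}

Here (1) comes from Minkowski's second theorem, (2) is Mahler's transference
theorem, and (3) is Davenport's lemma \cite{Dav} in the coordinates given by a
reduced basis.

An element $Z\in U(\Q_v)$ is the spectrum of an \'etale algebra $A$ of degree
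$d$, embedded by some $x\in A^3$. Let $P_1,\dots,P_d$ be the conjugates of
$x$. Then $C(u)=\prod_a(u\cdot P_a)$ is a {\em Chow form} of $Z$. We put
$\|C\|_v=\prod_a\|P_a\|_v$, and use the same definition for any product of
linear forms. By Gauss's lemma, $\|C\|_p$ is the largest absolute value of a
coefficient of $C$. For $Z\in U(\Q)$ the height is $H(Z)=\prod_v\|C\|_v$.

Normalize $P_a=(1,x_1^{(a)},x_2^{(a)})$. The form
$\omega=\bigwedge_a(dx_1^{(a)}\wedge dx_2^{(a)})$ is $\gS_d$-invariant, so it
is a rational top form on $\cH_d$ defined over $\Q$. Peyre's measures for the
height $H^3$ are
\[
\tau_v=\|C\|_v^{-3}|\omega|_v,\qquad
\tau=\tau_\infty\prod_p(1-p^{-1})^2\tau_p .
\]
The complement of $U(\Q_v)$ has measure zero.

Let $\mu_A$ be the measure $\|C\|_v^{-3}dx_1dx_2$ on $\PP^2(A)$. Its total
mass is $12^{r_1}(12\pi^2)^{r_2}$ if $A=\R^{r_1}\times\C^{r_2}$. If $v=p$, it
is $\GL_3(\co_A)$-invariant and has total mass
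$\Delta_A^{-1}\zeta_A(1)/\zeta_A(3)$. For $\Omega_v\subset U(\Q_v)$ we write
$\mu_A(\Omega_v)$ for the measure of the inverse image of $\Omega_v$ in
$\PP^2(A)$. Over $U(\Q_v)$, the map from $\PP^2(A)$ is a local isomorphism, is
$\theta_A$-to-one onto its image, and pulls $\tau_v$ back to $\mu_A$. Hence
\begin{equation}\label{eq:tau}
\tau_v(\Omega_v)=\sum_A\theta_A^{-1}\mu_A(\Omega_v),
\end{equation}
where $A$ runs through the isomorphism classes of \'etale algebras of
degree $d$.

\begin{prop}\label{prop:mass}
We have $\tau_p(U(\Q_p))=f_d(p^{-1})$. The value of $\tau_\infty(U(\R))$ is
$288+72\pi^2$ for $d=3$ and $864+432\pi^2+18\pi^4$ for $d=4$. In particular
\eqref{eq:peyre} holds.
\end{prop}
\begin{proof}
The real case follows from \eqref{eq:tau} and $\theta_A=r_1!\,r_2!\,2^{r_2}$.
By Serre's mass formula \cite{Ser}, the fields $A/\Q_p$ with ramification
index $e$ and residue degree $f$ satisfy
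$\sum\theta_A^{-1}\Delta_A^{-1}=f^{-1}p^{-f(e-1)}$. Hence $\tau_p(U(\Q_p))$ is
the coefficient of $t^d$ in
\[
\exp\Bigl(\sum_{e,f\ge1}\frac{1+p^{-f}+p^{-2f}}{fp^{f(e-1)}}\,t^{ef}\Bigr)
=\prod_{e\ge1}\prod_{k=0}^2(1-p^{1-e-k}t^e)^{-1}.
\]
Expanding the product gives $f_3$ and $f_4$.
\end{proof}

By G\"ottsche's formula \cite{Got}, this coefficient is
$p^{-2d}\#\cH_d(\mathbb F_p)$. The relation between mass formulae and Hilbert
schemes is due to Wood and Yasuda \cite{WoY}. Serre's formula also gives
\begin{equation}\label{eq:mass}
\sum_A\theta_A^{-1}\Delta_A^{-1}=1+p^{-1}+O(p^{-2}),
\end{equation}
where the unramified algebras contribute exactly $1$.

\section{The space of pencils of conics and parameterization}
\label{sec:pencil}

In this section $d=4$. Let $V$ be the space of quadratic forms in
$z_0,z_1,z_2$. Pairs of such forms parameterize quartic fields and rings
\cite{WrY,Bh04}. We consider them modulo $\GL_2$ only.

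For $Q=(Q_1,Q_2)\in V^2$, let $\Res_Q(u)$ be the resultant of $Q_1$, $Q_2$ and
$u\cdot z$. It is a quartic form in $u$ whose coefficients are integral
polynomials in $Q$, and $\Res_{gQ}=(\det g)^2\Res_Q$ for $g\in\GL_2$. Over a
field, it vanishes if and only if $Q_1$ and $Q_2$ have a common factor.
Otherwise it is a Chow form of $\{Q_1=Q_2=0\}$.

We identify $U$ with an open subset of $\Gr(2,V)$ by sending $Z$ to the pencil
of conics through it. For $Z\in U(\Q)$, let $W_Z\subset V(\Z)$ be the lattice
of integral forms vanishing on $Z$. If $Q$ is a basis of $W_Z$ and $e_Z$ is
the content of $\Res_Q$, then
\begin{equation}\label{eq:height}
H(Z)=\|\Res_Q\|_\infty/e_Z.
\end{equation}

\begin{defn}
Let $m$ be squarefree, and regard $\ell\in\PP^2(\Z/m\Z)$ as a linear form. We
denote by $\Lambda_{m,\ell}\subset V(\Z)$ the lattice of forms divisible by
$\ell$ modulo $m$. It has index $m^3$.
\end{defn}

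The reductions of $Q_1,Q_2$ modulo a prime are independent, so their greatest
common divisor has degree at most one. This gives the following.

\begin{lem}\label{lem:line}
Let $m$ be squarefree. There is an $\ell$ with $W_Z\subset\Lambda_{m,\ell}$ if
and only if $m\mid e_Z$, and then $\ell$ is unique.
\end{lem}

We identify the dual of $V(\Z)$ with the integral symmetric matrices
$h=(h_{kl})$ by $\langle h,z_kz_l\rangle=h_{kl}$. Then
\begin{equation}\label{eq:dual}
m\Lambda_{m,\ell}^*=\{h\mid h\ell\equiv0\bmod m\}.
\end{equation}

We next attach an ideal to $Z\in\sZ_4$. The coordinates $x_0,x_1,x_2$ span a
hyperplane of the $\Q$-vector space $K$. After multiplying $x$ by an element
of $K^\times$, we may assume that this hyperplane is the kernel of the trace,
and that the fractional ideal $\ga=(x_0,x_1,x_2)$ satisfies $\Tr(\ga)=\Z$.
This determines $x$ up to sign. Let $\ga^0$ be the lattice of elements of
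$\ga$ of trace zero. We put
\begin{gather*}
\gf=\ga\gd\subset\co_K,\qquad n=\N\gf,\\
j=[\ga^0:\Z x_0+\Z x_1+\Z x_2],\qquad
i=[\ga^2:\{F(x)\mid F\in V(\Z)\}].
\end{gather*}
Let $P_1,\dots,P_4\in\C^3$ be the conjugates of $x$.

\begin{prop}\label{prop:identity}
\begin{enumerate}[{\rm (1)}]
\item We have $\det\ga^0\asymp n\Delta_K^{-1/2}$, and
$|\det(P_a,P_b,P_c)|=jn\Delta_K^{-1/2}$ for distinct $a,b,c$. In particular
$Z\in U(\Q)$.
\item We have $e_Zi^2=j^4n$.
\end{enumerate}
\end{prop}
\begin{proof}
We have $\det\ga=n\Delta_K^{-1/2}$ and $\Tr(\ga)=\Z$, which gives the first
assertion. Take $x_3\in\ga$ of trace $1$. Then
$|\det(\sigma x_k)_{\sigma,\,0\le k\le3}|=j\det\ga$. The sum of the rows of
this matrix is $(0,0,0,1)$, and (1) follows.

For any four vectors $P_a\in\C^3$, the product
$\prod_{a<b<c}\det(P_a,P_b,P_c)$ is symmetric and has degree $3$ in each
vector. It is therefore a function $I(C)$ of $C=\prod_a(u\cdot P_a)$,
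homogeneous of degree $3$. Assume $I(C)\ne0$. The maximal minors of the
evaluation map $V(\C)\to\C^4$ form an element $\pi$ of
$\bigwedge^4V^*\cong\bigwedge^2V$, which is a Pl\"ucker vector of the kernel.
We claim that
\begin{equation}\label{eq:res}
\Res_Q=\pm I(C)\,C\qquad\text{if }Q_1\wedge Q_2=\pi .
\end{equation}
Both sides are $\SL_3$-covariant and of degree $4$ in each $P_a$. So it is
enough to take the three standard basis vectors and $(1,1,1)$. In this case
$I(C)=\pm1$, and $V(\Z)\to\Z^4$ is surjective with kernel spanned by
$z_0(z_1-z_2)$ and $z_1(z_0-z_2)$. These forms have no common factor modulo
any prime. Hence $\Res_Q$ is a primitive integral multiple of $C$, which
proves \eqref{eq:res}.

Now let the $P_a$ be the conjugates of $x$, and let $Q$ be a basis of $W_Z$.
The evaluation map has kernel $W_Z$, and its image is a lattice of covolume
$i(\N\ga)^2\Delta_K^{1/2}$. So $\pi$ is $Q_1\wedge Q_2$ times a number of this
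absolute value. By (1) and \eqref{eq:res},
\[
i^2(\N\ga)^4\Delta_K\Res_Q=\pm j^4n^4\Delta_K^{-2}\,C.
\]
The content of $C$ is $\N\ga=n/\Delta_K$. Comparing contents gives (2).
\end{proof}

\begin{lem}\label{lem:integral}
Let $p\nmid ij$ be a prime dividing $n$ exactly once, and let
$W_Z\subset\Lambda_{p,\ell}$. Suppose that $\gamma\in K$, that the matrix
$h=(\Tr(\gamma x_kx_l))$ is integral, and that $h\ell\equiv0\bmod p$. Then
$\gamma\ga$ is integral at $p$.
\end{lem}
\begin{proof}
We tensor everything with $\Z_p$. Then $\gf$ is a prime of norm $p$, so
$p\ga\subset p\gd^{-1}\subset\ga$ with indices $p$ and $p^3$. Since
$\Tr(p\gd^{-1})\subset p\Z_p=\Tr(p\ga)$, some element of
$p\gd^{-1}\setminus p\ga$ has trace zero. As $p\nmid j$, it equals $\ell'(x)$
for a linear form $\ell'\not\equiv0\bmod p$.

The evaluation map $V(\Z_p)\to\ga^2$ is surjective and sends
$\Lambda_{p,\ell'}$ into $p\gd^{-1}\ga$. Both of these submodules have index
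$p^3$, so $\Lambda_{p,\ell'}$ is the full inverse image of $p\gd^{-1}\ga$. It
therefore contains $W_Z$, and $\ell'=\ell$ by Lemma \ref{lem:line}. Now
\[
\Tr(\gamma\,p\gd^{-1}\ga)=\langle h,\Lambda_{p,\ell}\rangle\subset p\Z_p,
\]
which means that $\gamma\ga$ is integral.
\end{proof}

We finally express $\tau$ in terms of pencils. Let $S$ be the set of primes
$p\le y$, and put $\tau_S=\prod_{p\in S}\tau_p$. A pair $Q\in V(\Z_p)^2$ is
{\em primitive} if it is independent modulo $p$. We write $[Q]$ for the pencil
spanned by $Q$.

\begin{lem}\label{lem:volume}
Let $y$ be sufficiently large, and let $\Omega_\infty\subset U(\R)$ and
$\Omega_S\subset\prod_{p\in S}U(\Q_p)$ be measurable. Put
\begin{align*}
J_\infty&=\vol\{Q\in\GL_2(\Z)\backslash V(\R)^2\mid
[Q]\in\Omega_\infty,\ \|\Res_Q\|_\infty\le1\},\\
J_S&=\int\prod_{p\in S}\|\Res_Q\|_p^{-3}\,dQ,
\end{align*}
the integral being over primitive $Q\in\prod_{p\in S}V(\Z_p)^2$ with
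$[Q]\in\Omega_S$. Then
\[
J_\infty J_S=\frac{\zeta(2)}6\,\tau_\infty(\Omega_\infty)\tau_S(\Omega_S)
\prod_{p\in S}(1-p^{-1})(1-p^{-2}).
\]
\end{lem}
\begin{proof}
Write $Q$, as a $2\times6$ matrix, in the form $gQ(b)$ with $g\in\GL_2$ and
$Q(b)=(1_2\ \ b)$. Then $dQ=|\det g|^4dg\,db$, where $dg$ is the additive
measure. Put $\tau'_v=\|\Res_{Q(b)}\|_v^{-3}db$.

The canonical bundle of $\Gr(2,V)$ is $\co(-6)$, and $I(\Res_Q)$ has degree
$6$ in $Q_1\wedge Q_2$. Hence $db/I(\Res_{Q(b)})$ is an $\SL_3$-invariant top
form on $U$. So is $\omega/I(C)$. As $U$ is a single geometric orbit, the two
forms differ by a constant $c\in\Q^\times$. The ratio $|I(C)|_v/\|C\|_v^3$ does
not depend on the scaling of $C$, so $\tau'_v=|c|_v\tau_v$.

By Minkowski's formula, the part $|\det g|\le t$ of
$\GL_2(\Z)\backslash\GL_2(\R)$ has $dg$-volume $\zeta(2)t^2/2$. The integral
of $|\det g|^4$ over it is then $\zeta(2)t^6/6$, and so
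$J_\infty=\zeta(2)\tau'_\infty(\Omega_\infty)/6$. For fixed $b$, the
$g\in\GL_2(\Q_p)$ with $gQ(b)$ primitive form one coset of $\GL_2(\Z_p)$. The
integral of $|\det g|_p^{-2}dg$ over this coset is $(1-p^{-1})(1-p^{-2})$.
Finally, $c$ disappears by the product formula once $S$ contains the primes at
which $c$ is not a unit.
\end{proof}

\section{Mean values over number fields}\label{sec:mean}

Let $d=3$ or $4$. Let $\sK(X)$ be the set of isomorphism classes of fields $K$
of degree $d$ with Galois group $\gS_d$ and $\Delta_K\le X$. Put
$L_K(s)=\zeta_K(s)/\zeta(s)$. We need three known results.

\begin{thm}\label{thm:known}
\begin{enumerate}[{\rm (1)}]
\item Fix \'etale algebras $A_v$ of degree $d$ for $v=\infty$ and for the
primes $v\le y$. The number of $K\in\sK(X)$ with $K_v\cong A_v$ for these $v$
is asymptotic to
\[
\frac{X}{2\theta_{A_\infty}}
\prod_{p\le y}\frac{1-p^{-1}}{\theta_{A_p}\Delta_{A_p}}
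\prod_{p>y}\sum_A\frac{1-p^{-1}}{\theta_A\Delta_A}.
\]
\item There are $\delta_0,k_0>0$ with the following property. If splitting
types are prescribed at the primes dividing a squarefree number $q$, then the
number of such $K\in\sK(X)$ differs from the main term given by {\rm (1)} by
$O(q^{k_0}X^{1-\delta_0})$.
\item The functions $L_K(s)$ are entire. There is $0<\delta<1/20$ such that,
for all but $O(X^{1/2})$ fields $K\in\sK(X)$, the function $L_K(s)$ has no
zero with $\mathrm{Re}(s)\ge1-3\delta$ and $|\mathrm{Im}(s)|\le(\log X)^3$.
\end{enumerate}
\end{thm}

Part (1) goes back to Davenport--Heilbronn \cite{DH} and Bhargava \cite{Bh05};
see \cite[Theorem 1.3]{Bh14} for this form. Part (2) is due to
Taniguchi--Thorne \cite{TT} for $d=3$ and to Cho--Kim \cite{CK1} for $d=4$;
see also \cite[Section 2]{CK2} and \cite{EPW}. Part (3) is the zero density
theorem of Kowalski--Michel \cite{KM}, which applies because $L_K$ is
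automorphic; see \cite[Sections 3, 4.1]{CK2}. Our way of combining (2) and (3)
follows \cite{CK2}.

Let $L_{K,y}(s)$ be $L_K(s)$ with the Euler factors at $p\le y$ removed.

\begin{prop}\label{prop:ideals}
\begin{enumerate}[{\rm (1)}]
\item For fixed $y\ge1$ and $k=1,2$, the mean of $L_{K,y}(1)^k$ over $\sK(X)$
has a limit as $X\to\infty$. This limit is $1+O(1/y)$.
\item Uniformly for $X,Y>0$, the number of pairs $(K,\gb)$ with $K\in\sK(X)$
and $\gb$ an integral ideal of norm at most $Y$ is $O(XY)$.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose that $K$ is not exceptional in Theorem \ref{thm:known} (3) and that
$|t|\le(\log X)^2$. Apply the Borel--Carath\'eodory theorem and the three
circles theorem to $\log L_K$ on discs with centre $2+\sqrt{-1}\,t$. This gives
$L_K(1-\delta+\sqrt{-1}\,t)\ll X^\eps$. In all other cases we use the convexity
bound $O((X(1+|t|)^3)^\delta)$. Together these give
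\begin{equation}\label{eq:lindelof}
\sum_{K\in\sK(X)}|L_K(1-\delta+\sqrt{-1}\,t)|^k\ll X^{1+\eps}e^{|t|}
\qquad(t\in\R,\ k=1,2).
\end{equation}
Write $L_{K,y}(s)^k=\sum a_K(n)n^{-s}$. Shift the integral of
$L_{K,y}(1+s)^k\Gamma(s)Y^s$ to $\mathrm{Re}(s)=-\delta$. By
\eqref{eq:lindelof} and the decay of the gamma function,
\[
\sum_{K\in\sK(X)}L_{K,y}(1)^k
=\sum_{n\ge1}\frac{e^{-n/Y}}n\sum_{K\in\sK(X)}a_K(n)
+O_y(X^{1+\eps}Y^{-\delta}).
\]
The number $a_K(n)$ is $O(n^\eps)$ and depends only on the splitting types at
the primes dividing $n$. By Theorem \ref{thm:known} (2), the inner sum is
\begin{equation}\label{eq:coeff}
\bar a(n)\,\#\sK(X)+O(n^{k_0+\eps}X^{1-\delta_0}),
\end{equation}
where $\bar a$ is multiplicative and $\bar a(n)\ll n^\eps$. The unramified
algebras are weighted like the conjugacy classes of $\gS_d$, and a permutation
has one fixed point on average. With \eqref{eq:mass} this gives
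$\bar a(p)=O(1/p)$. Hence $\sum\bar a(n)/n$ converges absolutely, and its
value is $\prod_{p>y}(1+O(p^{-2}))$. We obtain (1) by taking $Y=X^\eta$ with
$\eta=\delta_0/(2k_0+4)$.

For (2) we take $y=k=1$, and we may assume $Y\ge1$. The number of ideals of
norm at most $Y$ is $\sum_{n\le Y}a_K(n)\lfloor Y/n\rfloor$. For
$Y\le X^\eta$, the claim therefore follows from \eqref{eq:coeff}. For
$Y>X^\eta$, shift the integral of $\zeta_K(s)\Gamma(s)Y^s$ to
$\mathrm{Re}(s)=1-\delta$. By \eqref{eq:lindelof} and (1),
\[
\sum_{K\in\sK(X)}\sum_{\gb}e^{-\N\gb/Y}
=Y\sum_{K\in\sK(X)}\kappa_K+O(X^{1+\eps}Y^{1-\delta})\ll XY.\qedhere
\]
\end{proof}

\begin{defn}
For a local condition $\Omega$ we put
\[
c_K(\Omega)=\frac{\kappa_K}3\,\mu_{K_\infty}(\Omega_\infty)
\prod_p\frac{\mu_{K_p}(\Omega_p)}{\zeta_{K_p}(1)}.
\]
\end{defn}

When no condition is imposed, this is Schanuel's constant for $\PP^2(K)$. The
quadratic analogue of the next formula is in \cite{Sch95,BDLPR}.

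\begin{prop}\label{prop:sum}
We have $\sum_{K\in\sK(X)}c_K(\Omega)=(\tau(\Omega)/6+o(1))\log X$.
\end{prop}
\begin{proof}
Let $y\ge2$ exceed the primes in $T$. Then
$\Delta_Kc_K(\Omega)=G_y(K)L_{K,y}(1)(1+O(y^{-2}))$, where
\[
G_y(K)=\frac13\,\mu_{K_\infty}(\Omega_\infty)
\prod_{p\le y}(1-p^{-1})\Delta_{K_p}\mu_{K_p}(\Omega_p)\ll(\log y)^3.
\]
By Theorem \ref{thm:known} (1), \eqref{eq:tau} and \eqref{eq:mass},
\[
\lim_{X\to\infty}\frac1X\sum_{K\in\sK(X)}G_y(K)
=\frac{\tau(\Omega)}6+O(1/y).
\]
By Proposition \ref{prop:ideals} (1), the mean of $(L_{K,y}(1)-1)^2$ tends to
a limit which is $O(1/y)$. So the Cauchy--Schwarz inequality gives
\[
\limsup_{X\to\infty}\Bigl|\frac1X\sum_{K\in\sK(X)}\Delta_Kc_K(\Omega)
-\frac{\tau(\Omega)}6\Bigr|\ll y^{-1/2}(\log y)^3.
\]
We let $y\to\infty$ and apply partial summation.
\end{proof}

\section{Points over a fixed field}\label{sec:field}

Let $K$ be a field of degree $d$ with Galois group $\gS_d$. Let
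$N_K(\Omega,B)$ be the number of $Z\in\sZ_d(\Omega,B)$ whose residue field is
isomorphic to $K$. The field $K$ has no non-trivial automorphisms and no
intermediate fields. So such $Z$ correspond bijectively to the points of
$\PP^2(K)$ of height at most $B$ which satisfy $\Omega$.

\begin{prop}\label{prop:schanuel}
\begin{enumerate}[{\rm (1)}]
\item For $B\ge\Delta_K^{1/2}$,
\[
N_K(\Omega,B)=c_K(\Omega)B^3
+O_\Omega\bigl(B^3\Delta_K^{-1+\eps}(\Delta_K^{1/2}/B)^{1/d}\bigr).
\]
\item If $d=3$, then $N_K(\Omega,B)\ll\kappa_KB^3/\Delta_K$ for all $B$, and
$N_K(\Omega,B)=0$ unless $\Delta_K\ll B^2$.
\end{enumerate}
\end{prop}

We average a lattice point count over the Arakelov class group. The skew
lattices are controlled by ideals of small norm, as in the study of periodic
torus orbits \cite{ELMV}.

\begin{proof}
Let $w$ run through the infinite places of $K$, with local degrees $d_w$, and
fix one of them, $w_0$. Let $G$ be the group of
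$g=(g_w)\in\prod_w\R_{>0}$ with $\prod g_w^{d_w}=1$. We use the Lebesgue
measure in the coordinates $(d_w\log g_w)_{w\ne w_0}$, and we let
$G_0\subset G$ be the unit cube in these coordinates. For $z\in K_\infty^3$ put
$M(z)=\prod\|z_w\|^{d_w}$. Let $\cF$ be the set of $z$ which define a point of
$\Omega_\infty$ and satisfy $M(z)\le1$ and $(\|z_w\|M(z)^{-1/d})_w\in G_0$.
This set is bounded and semialgebraic, and it depends only on $\Omega_\infty$
and the signature $(r_1,r_2)$ of $K$. Writing $z=z_0(1,x_1,x_2)$, we find
\[
\vol\cF=\tfrac13\,2^{r_1}(2\pi)^{r_2}\mu_{K_\infty}(\Omega_\infty).
\]

Let $\ga$ run through representatives of the ideal classes. Call $x\in\ga^3$
{\em admissible} if, for each $p\in T$, it generates $\ga\otimes\Z_p$ and
defines a point of $\Omega_p$. This is a congruence condition whose modulus is
bounded in terms of $\Omega$. Its density is
$\varphi=\prod_{p\in T}\Delta_{K_p}\mu_{K_p}(\Omega_p)/\zeta_{K_p}(1)$. For
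$g\in G$, the lattice $\Gamma=(B\,\N\ga)^{-1/d}g\ga$ has covolume
$\Delta_K^{1/2}/B$. Let $n(\ga,g)$ be the number of points of
$\Gamma^3\cap\cF$ which come from admissible $x$. Unfolding gives
\begin{equation}\label{eq:unfold}
\sum_{\gb}N_K(\Omega,B/\N\gb)
=\frac1{w_K}\sum_\ga\int_{G/\co_K^\times}n(\ga,g)\,dg,
\end{equation}
where $\gb$ runs through the integral ideals prime to $T$ and $w_K$ is the
number of roots of unity. By the class number formula, the measure on the
right has total mass
\begin{equation}\label{eq:total}
2^{-r_1}(2\pi)^{-r_2}\kappa_K\Delta_K^{1/2}\ll\Delta_K^{1/2+\eps}.
\end{equation}

Put $\lambda=\lambda_d(\Gamma)$. The three components of a point of $\cF$ are
linearly independent over $\R$. Hence $n(\ga,g)=0$ unless
$\lambda_3(\Gamma)\ll1$, and Lemma \ref{lem:lattice} (1) gives
\[
n(\ga,g)\ll B^3\Delta_K^{-3/2}\max(1,\lambda)^{3(d-3)}.
\]
For $d=3$ this proves (2). In general we use this bound when $\lambda>1$, and
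Lemma \ref{lem:lattice} (3) when $\lambda\le1$. Since $3(d-3)\le d-1$, we
obtain in all cases
\begin{equation}\label{eq:count}
n(\ga,g)=B^3\Delta_K^{-3/2}
\bigl(\varphi\vol\cF+O_\Omega(\lambda+\lambda^{d-1})\bigr).
\end{equation}

Put $\lambda_0=(\Delta_K^{1/2}/B)^{1/d}$, and suppose that $\lambda>b\lambda_0$
with $b\ge1$. By Lemma \ref{lem:lattice} (2), there is a non-zero
$\xi\in(\ga\gd)^{-1}$ with
\[
|\xi_w|\ll g_w(B\,\N\ga)^{-1/d}(b\lambda_0)^{-1}\qquad\text{for all }w.
\]
The integral ideal $\xi\ga\gd$ has norm $O(b^{-d}\Delta_K^{1/2})$. It
determines $\ga$, and it determines $\xi$ up to a unit. For given $\xi$, the
inequalities confine $g$ to a simplex of volume $O((\log\Delta_K)^{d-1})$.
Therefore the pairs $(\ga,g)$ with $\lambda>b\lambda_0$ have measure
$O(b^{-d}\Delta_K^{1/2+\eps})$. Together with \eqref{eq:total}, this shows that
the integral of $\lambda^k$ is $O(\lambda_0^k\Delta_K^{1/2+\eps})$ for
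$1\le k\le d-1$. Hence, for every $B>0$, the sum \eqref{eq:unfold} equals
\[
\frac{\kappa_K\,\varphi\,\mu_{K_\infty}(\Omega_\infty)}{3\Delta_K}B^3
+O_\Omega\bigl(B^3\Delta_K^{-1+\eps}(\lambda_0+\lambda_0^{d-1})\bigr).
\]
All the powers of $B$ which occur here have exponent greater than $2$. So the
series in the M\"obius inversion over $\gb$ are bounded uniformly in $K$. The
main term is multiplied by $\prod_{p\notin T}\zeta_{K_p}(3)^{-1}$, and (1)
follows.
\end{proof}

\section{Upper bounds for quartic points}\label{sec:upper}

In this section and the next, $d=4$. For $Z\in\sZ_4$ we use the notation
$x$, $P_a$, $\ga$, $\gf$, $n$, $i$, $j$ of Section \ref{sec:pencil}. We also put
\[
t=(Bn/\Delta_Z)^{1/4},\qquad w=(B^3/(n\Delta_Z))^{1/4},
\]
so that $n\Delta_Z^{-1/2}=t^3/w$.

\begin{defn}
Let $R\ge1$. We call $Z\in\sZ_4(B)$ {\em $R$-regular} if $w\le R$ and the
squarefull part of $n$ is at most $R^3$.
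\end{defn}

\begin{prop}\label{prop:upper}
The number of $Z\in\sZ_4(B)$ with $X<\Delta_Z\le2X$ is $O(B^3)$, and it is zero
unless $X\ll B^3$. All but $O(B^3/R)$ of these points are $R$-regular. The
implied constants are absolute. In particular $\#\sZ_4(B)\ll B^3\log2B$ for
$B\ge1$.
\end{prop}
\begin{proof}
Fix $K$ and $\gf$, and hence $\ga$. The condition $H(Z)\le B$ reads
$\prod\|P_a\|\le t^4$. Choose integers $k_a$ such that $t_a=2^{k_a}t$ satisfies
$t_a/2<\|P_a\|\le t_a$. Number the conjugates so that $k_1\le\dots\le k_4$, and
put $s=-(k_1+k_2+k_3)$. From $\sum k_a<4$ we get $s\ge-2$, $k_4<s+4$ and
$k_1>-3s-8$. So for given $s$ there are $O((s+3)^3)$ choices of the $k_a$. By
Proposition \ref{prop:identity} (1) we have $jt^3/w\le6t_1t_2t_3$, that is,
\begin{equation}\label{eq:js}
2^sj\le6w.
\end{equation}

The box in $K_\infty$ with radii $t_a$ has volume $\asymp t_1t_2t_3t_4$ and
contains a point of trace $\gg t_4$. By convexity, its section by the kernel
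of the trace has volume $O(t_1t_2t_3)$. This section contains the independent
vectors $x_0,x_1,x_2$ of $\ga^0$. By Lemma \ref{lem:lattice} (1) it contains
$O(2^{-s}w)$ points of $\ga^0$. Cubing and summing over the $k_a$, we see that
$(K,\gf)$ arises from $O(w^3)$ points $Z$. By \eqref{eq:js} it arises from none
unless $w\gg1$, which forces $X\ll B^3$.

By Proposition \ref{prop:ideals} (2), there are $O(B^3w_0^{-4})$ pairs
$(K,\gf)$ with $X<\Delta_K\le2X$ and $w_0<w\le2w_0$. They give $O(B^3/w_0)$
points. Summing dyadically over $w_0\gg1$ gives $O(B^3)$, and summing over
$w_0\ge R$ gives $O(B^3/R)$.

If $n$ has squarefull part $q$, then $\gf$ is divisible by one of the
$O(q^\eps)$ ideals of norm $q$. The bound for the number of pairs is then
multiplied by $q^{-1+\eps}$. The sum of $q^{-1+\eps}$ over squarefull $q>R^3$
is $O(1/R)$, which completes the proof.
\end{proof}

Recall that $S$ is the set of primes $p\le y$. Let $m_Z$ be the largest divisor
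of $e_Z$ which is prime to $S$.

\begin{lem}\label{lem:regular}
Let $Z\in\sZ_4(B)$ be $R$-regular.
\begin{enumerate}[{\rm (1)}]
\item With constants depending on $R$, we have $\|P_a\|\asymp t$ and
$\det\ga^0\asymp t^3$. The point $Z$ lies in a compact semialgebraic set
$\cC_R\subset U(\R)$ which depends only on $R$. The integers $i$, $j$ and the
squarefull part of $e_Z$ are bounded in terms of $R$.
\item Let $y$ be large in terms of $R$. Then $m_Z$ is squarefree, and each of
its prime factors is prime to $ij$ and divides $n$ exactly once. With constants
depending on $R$ and $y$,
\[
m_Z\asymp e_Z\asymp n\asymp B^3/\Delta_Z.
\]
\end{enumerate}
\end{lem}
\begin{proof}
We have $w\asymp1$. By \eqref{eq:js}, the integers $s$, $j$ and $k_a$ are
bounded. Proposition \ref{prop:identity} (1) then gives
$|\det(P_a,P_b,P_c)|\gg\|P_a\|\,\|P_b\|\,\|P_c\|$, and these inequalities
define $\cC_R$. The remaining assertions follow from $e_Zi^2=j^4n$ and the
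bound for the squarefull part of $n$.
\end{proof}

We now show that the lattices attached to a typical point are not very skew.
Fix $0<\beta<1$, and put
\[
Y=B^{(1-\beta)/100},\qquad\rho_m=(Bm)^{1/4}.
\]

\begin{prop}\label{prop:skew}
Fix $R$ and $y$ as in Lemma \ref{lem:regular} {\rm (2)}. Consider the
$R$-regular $Z\in\sZ_4(B)$ with $m=m_Z\le B^\beta$, and let $\ell$ be given by
Lemma \ref{lem:line}. All but $o(B^3)$ of them satisfy
\[
\max\bigl(\lambda_2(W_Z),\lambda_6(\Lambda_{m,\ell})\bigr)\le Y\rho_m.
\]
\end{prop}
\begin{proof}
Constants may depend on $R$ and $y$. Put $\Lambda=\Lambda_{m,\ell}$ and
$\rho=\rho_m$. Let $Q_1,Q_2$ be a basis of $W_Z$ with $|Q_k|=\lambda_k(W_Z)$.
The function $\|\Res_Q\|_\infty/|Q_1\wedge Q_2|^2$ is continuous and positive
on $\cC_R$. So \eqref{eq:height} gives $|Q_1||Q_2|\ll\rho^2$. We count the $Z$
for which the asserted inequality fails. Let $C_0\ge1$ be a large absolute
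constant.

{\em Case 1: $\lambda_6(\Lambda)\le C_0|Q_2|$.}
Here $|Q_2|\gg Y\rho$, and so $|Q_1|\ll\rho/Y$. The Galois group permutes the
three singular conics through $Z$ transitively, so $Q_1$ is non-singular. Also
$Q_1$ is primitive, and it is divisible by $\ell$ modulo $m$. Hence $m$ divides
its discriminant, and $Q_1$ determines $(m,\ell)$ up to $O(B^\eps)$ choices.

Given $Q_1$, $m$ and $\ell$, the point $Z$ is determined by the projection of
$Q_2$ orthogonal to $Q_1$. The projection of $\Lambda$ has rank $5$ and
covolume $m^3/|Q_1|$, and its last minimum is $O(\rho^2/|Q_1|)$. So there are
$O(\rho^{10}|Q_1|^{-4}m^{-3})$ choices of $Z$. A dyadic range
$|Q_1|\asymp b$, $m\asymp M$ therefore contributes
\[
\ll B^\eps b^2\rho_M^{10}M^{-3}\ll B^{3+\eps}Y^{-2}.
\]
The total in this case is $o(B^3)$.

{\em Case 2: $\lambda_6(\Lambda)>C_0|Q_2|$.}
Here $\lambda_6(\Lambda)>Y\rho$. By Lemma \ref{lem:lattice} (2) and
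\eqref{eq:dual}, there is an integral $h\ne0$ with $h\ell\equiv0\bmod m$ and
$|h|\ll m/\lambda_6(\Lambda)$, the constant being absolute. The integers
$\langle h,Q_k\rangle$ are divisible by $m$ and are $O(m/C_0)$, so they vanish.
Thus $h$ is a linear form on $V(\Q)/\Q W_Z\cong K$, and
\[
h=(\Tr(\gamma x_kx_l))=\sum_a\gamma_a\,P_a\,{}^tP_a
\]
for some $\gamma\in K^\times$ with conjugates $\gamma_a$. By Lemma
\ref{lem:regular} (1), the matrices $t^{-2}P_a{}^tP_a$ range over a compact set
of linearly independent quadruples. Hence $\gamma_a\ll|h|t^{-2}$.

Since $h$ is integral, $\Tr(i\gamma\ga^2)\subset\Z$, that is,
$i\gamma\ga\subset\gf^{-1}$. By Lemma \ref{lem:integral}, the ideal
$\gamma\ga$ is integral at the primes dividing $m$. So $\gb=c\gamma\ga$ is an
integral ideal, where $c=in/m$ is a bounded integer. Using
$m\asymp n\asymp B^3/\Delta_Z$, we find
\[
\Delta_Z\N\gb\ll\frac{|h|^4n}{t^8}
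\ll\frac{m^3}{Y^4B}\cdot\frac{\Delta_Z^2}{B^2n}\ll\frac{B^3}{Y^4}.
\]
By Proposition \ref{prop:ideals} (2), there are $O(B^3Y^{-4}\log B)$ such pairs
$(K,\gb)$.

It remains to bound the number of $Z$ which give the same pair. The vector
$x'=c\gamma x\in\gb^3$ represents $Z$. The norms of its four conjugates are at
most $B^{O(1)}$ and have product at least $1$. So they lie in one of
$O((\log B)^4)$ systems of dyadic intervals. Suppose that $Z$ and $\tilde Z$
give the same pair and the same system. Then $\tilde Z$ is represented by
$(c\gamma)^{-1}\tilde x'\in\ga^3$, all of whose conjugates are $O(t)$. Now
\[
t^4=Bn/\Delta_Z\asymp m^2/B^2\ll1.
\]
Hence an element of $\ga$ of length $O(t)$ has $O(1)$ possible traces. The
lattice $\ga^0$ has covolume $\asymp t^3$ and contains three independent
vectors of length $O(t)$, so each trace occurs $O(1)$ times. Thus there are
$O(1)$ choices of $\tilde Z$. The total in this case is
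$O(B^3Y^{-4}(\log B)^5)$.
\end{proof}

\section{Pencils with a fixed line}\label{sec:count}

We first show that few of the lattices \eqref{eq:dual} have a short vector.

\begin{lem}\label{lem:short}
Let $1\le J\le M^{1/2}$. There are $O(J^2M^{2+\eps})$ pairs $(m,\ell)$, with
$m\le M$ squarefree, such that $h\ell\equiv0\bmod m$ for some integral
symmetric matrix $h$ with $0<\|h\|\le J$.
\end{lem}
\begin{proof}
Given $h$ and $m$, let $q_0$ and $q$ be the products of the primes $p\mid m$
modulo which $h$ has rank $0$ and rank $1$, respectively. The number of $\ell$
is $O(M^\eps q_0^2q)$, and it is zero unless $m/q_0$ divides $\det(h/q_0)$. We
divide $h$ and $m$ by $q_0$. It then suffices to prove that
\begin{equation}\label{eq:short}
\sum_{0<\|h\|\le J}\ \sum_{m}q\ll J^2M^{2+\eps},
\end{equation}
where $m\le M$ runs through the squarefree divisors of $\det h$ which are prime
to the content of $h$. Indeed, \eqref{eq:short} with $J/q_0$ and $M/q_0$ in
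place of $J$ and $M$ saves a factor $q_0^4$, so the sum over $q_0$ converges.

A matrix of rank one is an integer multiple of $b\,{}^tb$ with $b\in\Z^3$.
There are $O(J^{3/2})$ of them, and they contribute $O(J^{3/2}M^2)$.

If $h$ has rank two, then $q$ divides both $m$ and a fixed non-zero minor. The
inner sum is therefore $O(M^{1+\eps})$. The number of singular $h$ is
$O(J^{4+\eps})$. To see this we may assume $h_{00}\ne0$, as only $O(J^3)$
matrices have zero diagonal. Then $\det h=0$ means
\[
(h_{00}h_{11}-h_{01}^2)(h_{00}h_{22}-h_{02}^2)=(h_{00}h_{12}-h_{01}h_{02})^2.
\]
If the right side is non-zero, we use the divisor bound. Otherwise the first
row determines $h_{12}$ and one of $h_{11}$, $h_{22}$. So rank two contributes
$O(J^4M^{1+\eps})$.

If $h$ has rank three, there are $O(M^\eps)$ choices of $m$. After one of
finitely many unimodular changes of variables, we may assume that the upper
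left $2\times2$ block $h'$ is non-singular. There are $O(J^{3+\eps})$ choices
of $h'$ and of $q\mid\det h'$. Let $q'\ll J$ be the greatest common divisor of
$q$ and the entries of $h'$. Modulo a prime dividing $q'$, the vector
$(h_{02},h_{12})$ vanishes. Modulo a prime dividing $q/q'$, it lies on the line
spanned by the columns of $h'$, and it determines $h_{22}$. Hence $q$ times the
number of possible last columns is
\[
\ll q\,(J^2/q+J)(Jq'/q+1)\ll J^3,
\]
because $q\ll J^2$. So rank three contributes $O(J^6M^\eps)$. As $J^2\le M$,
this proves \eqref{eq:short}.
\end{proof}

Let $\Omega'=\Omega'_\infty\times\Omega'_S$. Here $\Omega'_\infty\subset U(\R)$
is compact and semialgebraic, and $\Omega'_S$ is a compact open subset of
$\prod_{p\in S}\Gr(2,V)(\Q_p)$ on which no component of the resultant vanishes.
We take $y$ large enough for Lemma \ref{lem:volume}, and put
\[
\tau^{(y)}(\Omega')=\tau_\infty(\Omega'_\infty)\,\tau_S(\Omega'_S)
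\prod_{p\le y}(1-p^{-1})^2,
\]
where pencils outside $U$ are given measure zero.

\begin{defn}\label{defn:triple}
Let $\sM(\Omega',\beta,B)$ be the set of triples $(m,\ell,W)$ with the
following properties.
\begin{enumerate}[{\rm (a)}]
\item The integer $m\le B^\beta$ is squarefree and prime to $S$, and
$W\subset\Lambda_{m,\ell}$ is a sublattice of rank two.
\item A basis $Q$ of $W$ is primitive at each $p\in S$, and it satisfies
$[Q]\in\Omega'$ and
$\|\Res_Q\|_\infty\prod_{p\in S}\|\Res_Q\|_p\le Bm$.
\item Both $\lambda_2(W)$ and $\lambda_6(\Lambda_{m,\ell})$ are at most
$Y\rho_m$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:triples}
As $B\to\infty$,
\[
\#\sM(\Omega',\beta,B)=\Bigl(\frac\beta6\,\tau^{(y)}(\Omega')
\prod_{p>y}(1+p^{-2})+o(1)\Bigr)B^3\log B.
\]
\end{prop}
\begin{proof}
Call $(m,\ell)$ {\em good} if $\lambda_6(\Lambda_{m,\ell})\le\rho_mY^{-12}$.
For a good pair we count the $W$ by their reduced bases, as in \cite{Sch68}.
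That is, we count the $Q\in\Lambda_{m,\ell}^2$ up to sign with
$|Q_1|\le|Q_2|$ and $0\le2(Q_1,Q_2)\le|Q_1|^2$. The boundary of this domain has
volume zero, so it only affects the error term below.

The conditions at $S$, and the integer $e=\prod_{p\in S}\|\Res_Q\|_p^{-1}$,
depend only on $Q$ modulo a fixed integer $q$ composed of primes of $S$. Since
$q$ is prime to $m$, each class modulo $q$ meets $\Lambda_{m,\ell}^2$ in a
translate of $q\Lambda_{m,\ell}^2$. This lattice has covolume $q^{12}m^6$. For
a given class, the real conditions in (b) define a semialgebraic set of volume
$(Bme)^3J_\infty$. By homogeneity, the condition $|Q_2|\le Y\rho_m$ changes
this volume by $o(\rho_m^{12})$, uniformly in $m$. The error in Lemma
\ref{lem:lattice} (3) is $O(\rho_m^{12}Y^{-1}m^{-6})$. The sum of $q^{-12}e^3$
over the classes is $J_S$. Hence the number of $W$ is
\[
(J_\infty J_S+o(1))B^3m^{-3},
\]
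uniformly for good pairs.

If $M/2<m\le M\le B^\beta$ and $(m,\ell)$ is not good, then the lattice
\eqref{eq:dual} has a non-zero vector of norm at most $J$, where
$J\asymp MY^{12}/\rho_M$. We have
$J^2/M\ll Y^{24}(M/B)^{1/2}\le Y^{-26}$. By Lemma \ref{lem:short}, there are
$O(M^{3+\eps}Y^{-26})$ such pairs. By (c) and Lemma \ref{lem:lattice} (1), each
of them occurs in $O(Y^{12}B^3M^{-3})$ triples. So these pairs contribute
$o(B^3)$, both to $\#\sM$ and to the sum of $B^3m^{-3}$.

Finally, $\#\PP^2(\Z/m\Z)=\prod_{p\mid m}(p^2+p+1)$. The sum of $m^{-3}$ over
all the pairs $(m,\ell)$ is therefore asymptotic to
\[
\beta\log B\prod_{p\le y}(1-p^{-1})\prod_{p>y}(1-p^{-4}).
\]
The formula now follows from Lemma \ref{lem:volume}.
\end{proof}

In Definition \ref{defn:triple}, the lattice $W$ need not be primitive outside
$S$, and $m$ need not be the whole of $m_Z$. We now remove such triples.

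\begin{prop}\label{prop:sieve}
Suppose that every rational point of $\Omega'$ belongs to $\sZ_4$. Then all but
$O(y^{-1}B^3\log2B)$ elements of $\sM(\Omega',\beta,B)$ have the form
$(m_Z,\ell,W_Z)$ with $Z\in\sZ_4(B)$. The implied constant is absolute.
\end{prop}
\begin{proof}
Let $Z$ be the base locus of $W$. Put $k=[W_Z:W]$ and $b=\gcd(m,k)$. Then $k$
is prime to $S$. At the primes dividing $m/b$ the lattices $W$ and $W_Z$ agree,
so $m/b$ divides $m_Z$ by Lemma \ref{lem:line}. Write $m_Z=qm/b$. By
\eqref{eq:height}, the inequality in (b) says that
\[
H(Z)\le Bb/(k^2q).
\]
If $k=q=1$, the triple has the asserted form.

Fix $Z$, $k$, $b$ and $q$. Then $m$ is determined. There are $\sigma(k)$
choices of $W$, where $\sigma(k)$ is the sum of the divisors of $k$. Modulo a
prime dividing $m/b$, the line $\ell$ is determined. Modulo a prime $p\mid b$,
there are at most $2$ choices if $p^2\nmid k$, since $W$ is then non-zero
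modulo $p$. If $p^2\mid k$, there are at most $3p^2$ choices. By Proposition
\ref{prop:upper}, the number of triples with $kq>1$ is at most a constant times
$B^3\log2B$ times
\[
\prod_{p>y}\frac1{1-p^{-3}}\Bigl(1+\frac{(p+1)(1+2p^3)}{p^6}
+\sum_{l\ge2}\frac{\sigma(p^l)(1+3p^5)}{p^{6l}}\Bigr)-1.
\]
Each factor is $1+O(p^{-2})$, so this expression is $O(1/y)$.
\end{proof}

\section{Density theorems}\label{sec:density}

We first treat the two ranges of the discriminant separately.

\begin{prop}\label{prop:small}
Theorem \ref{thm:refined} {\rm (1)} holds for $d=3,4$ and $0<\nu<2$.
\end{prop}
\begin{proof}
Sum Proposition \ref{prop:schanuel} (1) over $K\in\sK(B^\nu)$. The main term is
given by Proposition \ref{prop:sum}. Since $\#\sK(X)\ll X$, the sum of the
error terms is $O(B^{3-(2-\nu)/(2d)+\eps})$.
\end{proof}

\begin{prop}\label{prop:large}
For any local condition $\Omega$ and any $0<\beta_0<1$,
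\[
\#\{Z\in\sZ_4(\Omega,B)\mid\Delta_Z>B^{3-\beta_0}\}
=\Bigl(\frac{\beta_0}6\,\tau(\Omega)+o(1)\Bigr)B^3\log B.
\]
\end{prop}
\begin{proof}
Let $N(B)$ be the left side divided by $B^3\log B$. Fix $R$, and let $y$ be
large in terms of $R$ and $T$. By Proposition \ref{prop:upper}, only
$O(R^{-1}B^3\log B)$ elements of $\sZ_4(B)$ are not $R$-regular.

For the upper bound, take $\beta_0<\beta<1$. Let $\Omega'_\infty$ be the
closure of $\Omega_\infty\cap\cC_R$, and let
$\Omega'_S=\prod_{p\in S}\Omega'_p$. Here $\Omega'_p=\Omega_p$ for $p\in T$.
For the other $p\in S$, let $\Omega'_p$ be the set of pencils with a primitive
basis $Q$ satisfying $\|\Res_Q\|_p\ge p^{-k}$. By Lemma \ref{lem:regular} (1),
we can choose $k=k(R)$ so that every $R$-regular point of $\Omega$ lies in
$\Omega'$. We have $\tau^{(y)}(\Omega')\le\tau(\Omega)+O(1/y)$.

Let $Z\in\sZ_4(\Omega,B)$ be $R$-regular with $\Delta_Z>B^{3-\beta_0}$. By
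Lemma \ref{lem:regular} (2), the integer $m_Z$ is squarefree, and it is at most
$B^\beta$ for large $B$. By \eqref{eq:height} and Proposition \ref{prop:skew},
the triple $(m_Z,\ell,W_Z)$ lies in $\sM(\Omega',\beta,B)$ for all but $o(B^3)$
such $Z$. So Proposition \ref{prop:triples} gives
\[
\limsup_{B\to\infty}N(B)\le\frac\beta6\,\tau(\Omega)+O(1/y)+O(1/R).
\]

For the lower bound, take $0<\beta<\beta_0$. Consider the open subset of
$\prod_{p\in S}\Omega_p$ on which the algebra of one component is the
unramified quartic field, and the algebra of another is the product of $\Q_p$
and the unramified cubic field. By \eqref{eq:tau}, the proportions of these two
types in $U(\Q_p)$ tend to $1/4$ and $1/3$ as $p\to\infty$. So the proportion
of $\prod_{p\in S}\Omega_p$ outside this subset tends to $0$ as $y\to\infty$.
Choose a compact open set $\Omega'_S$ in this subset and a compact
semialgebraic set $\Omega'_\infty\subset\Omega_\infty$ such that
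$\tau^{(y)}(\Omega')\to\tau(\Omega)$ as $y\to\infty$.

The Galois group of a rational point of $\Omega'$ contains a $4$-cycle and a
$3$-cycle, so it is $\gS_4$. Hence Proposition \ref{prop:sieve} applies. By
Lemma \ref{lem:line}, distinct triples of the form $(m_Z,\ell,W_Z)$ give
distinct points $Z\in\sZ_4(\Omega,B)$. If such a $Z$ is $R$-regular, then
$\Delta_Z\gg B^{3-\beta}$ by Lemma \ref{lem:regular} (2), and so
$\Delta_Z>B^{3-\beta_0}$ for large $B$. Propositions \ref{prop:triples} and
\ref{prop:sieve} now give
\[
\liminf_{B\to\infty}N(B)\ge\frac\beta6\,\tau^{(y)}(\Omega')-O(1/y)-O(1/R).
\]

In both estimates the implied constants are absolute. We let $y\to\infty$, then
$R\to\infty$, and then $\beta\to\beta_0$.
\end{proof}

We can now prove the theorems of Section \ref{sec:introduction}.

\begin{proof}[Proof of Theorems \ref{thm:refined} and \ref{thm:main}]
For both values of $d$, the number of $Z\in\sZ_d(B)$ with $X<\Delta_Z\le2X$ is
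$O(B^3)$, and it is zero unless $X\ll B^{d-1}$. For $d=4$ this is Proposition
\ref{prop:upper}. For $d=3$ it follows from Propositions \ref{prop:schanuel}
(2) and \ref{prop:ideals} (1). This proves Theorem \ref{thm:refined} (2). It
also shows that, for fixed $\eta>0$ and large $B$,
\begin{equation}\label{eq:middle}
\#\{Z\in\sZ_d(B)\mid B^{2-\eta}<\Delta_Z\le B^{2+\eta}\}\ll\eta B^3\log B.
\end{equation}

By \eqref{eq:middle}, Proposition \ref{prop:small} extends to $\nu=2$. This
completes the case $d=3$. Let $d=4$, $2<\nu\le3$ and $0<\eta<\nu-2$. By
Proposition \ref{prop:large}, together with Theorem \ref{thm:refined} (2) if
$\nu=3$, the range $B^{2+\eta}<\Delta_Z\le B^\nu$ contributes
\[
\Bigl(\frac{\nu-2-\eta}6\,\tau(\Omega)+o(1)\Bigr)B^3\log B.
\]
We add the range $\Delta_Z\le B^2$, use \eqref{eq:middle}, and let $\eta\to0$.
This proves Theorem \ref{thm:refined} (1).

Finally, take $\nu=d-1$ and $\Omega_v=U(\Q_v)$ for all $v$. Then Theorem
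\ref{thm:main} follows from Theorem \ref{thm:refined} and Proposition
\ref{prop:mass}.
\end{proof}

\end{document}
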